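\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\R}{\mathbb{R}}

\begin{document}
\title{On the number of vertices of real plane algebraic curves\\ and the Edwards--Gordon conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A vertex of a plane curve is a critical point of its curvature. We prove that the maximal number of vertices of a real plane algebraic curve of degree $d\geqslant2$ is $d(3d-4)$ for even $d$ and $d(3d-4)-1$ for odd $d$. This solves a problem of R.\,Piene, C.\,Riener and B.\,Shapiro, who obtained the lower bound $d(2d-3)$. The same method shows that the graph of a real polynomial of degree $n\geqslant2$ has at most $n-1$ vertices, as conjectured by S.\,Edwards and R.\,Gordon.
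\end{abstract}

\section*{Introduction}

This paper is concerned with the real critical points of the curvature of an algebraic curve in the Euclidean plane. Let $\kappa$ be the signed curvature and let $\kappa'$ be its derivative with respect to arc length. The function $\kappa'$ does not depend on the orientation of the curve. For a graph $y=y(x)$ it equals
\begin{equation*}
\kappa'=\frac{y'''(1+y'^2)-3y'y''^2}{(1+y'^2)^3}.
\end{equation*}
By a curve of degree $d$ we mean the zero set of a squarefree real polynomial $f(x,y)$ of degree $d$. A \emph{vertex} is a nonsingular real point of the curve at which $\kappa'$ has an isolated zero. Thus lines and circles have no vertices.

For flexes, that is, for the zeroes of $\kappa$ itself, the count is classical. A real line tangent to a curve at two conjugate nonreal points is called a \emph{solitary bitangent}.

\medskip
\noindent\textbf{Theorem A (Klein \cite{Klein}; see also \cite{Viro,Wall}).} \textit{Suppose that a real projective plane curve of degree $d$ is nonsingular over $\mathbb C$ and that its dual has only ordinary nodes and cusps as singularities. If the curve has $w$ real flexes and $t$ solitary bitangents, then}
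\[
w+2t=d(d-2).
\]

So at most a third of the $3d(d-2)$ complex flexes can be real. The corresponding question for vertices was posed by R.\,Piene, C.\,Riener and B.\,Shapiro.

\medskip
\noindent\textbf{Problem (\cite[Problem 2]{PRS}).} \textit{Find the maximal number $v(d)$ of vertices of a real algebraic curve of degree $d$.}
\medskip

Vertices correspond to cusps of the evolute. The evolute of a generic curve has $3d(2d-3)$ complex cusps \cite[Art.~113]{Salmon}, which gives an upper bound of order $6d^2$. By deforming line arrangements, Piene, Riener and Shapiro proved that $v(d)\geqslant d(2d-3)$, again a third of the complex number. They left open whether even the leading coefficient of this estimate is correct. We are not aware of later improvements of either bound.

A related question concerns graphs of polynomials. S.\,Edwards and R.\,Gordon \cite{EG} made the following conjecture and proved it when $p''$ has only real zeroes.

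\medskip
\noindent\textbf{The Edwards--Gordon conjecture.} \textit{The graph of a real polynomial $p$ of degree $n\geqslant2$ has at most $n-1$ points of extreme curvature.}
\medskip

We prove this conjecture (Theorem~\ref{th.poly}), and we solve the problem above in every degree $d\geqslant 2$ (Theorem~\ref{th.main}):
\[
v(d)=\begin{cases}d(3d-4)&\text{if $d$ is even},\\ d(3d-4)-1&\text{if $d$ is odd}.\end{cases}
\]
The first values are $4,14,32,54,84$. Asymptotically, the sharp proportion of real vertices is therefore one half.

One step towards the upper bound resembles M.\,Tyaglov's proof \cite{Tyaglov} of the Hawaii conjecture of T.\,Craven, G.\,Csordas and W.\,Smith \cite{CCS}, which bounds the number of real zeroes of $(\varphi'/\varphi)'$ by the number of nonreal zeroes of a real polynomial $\varphi$. Tyaglov uses the fact that the zeroes being counted do not move when $\varphi$ is multiplied by $e^{-\sigma z}$. He gives $\sigma$ the extremal value $\sigma_*$ at which a first contact occurs, and this contact reduces the count to a simpler one. In our problem the vertices are the zeroes of $P'+P'''$, where $P$ is the support function, and they do not move when $P$ is replaced by $P-i\sigma$. We choose an extremal value $\sigma_*$ on each domain of a decomposition of the complex curve. The point of contact turns out to have a real tangent direction, which lets us charge the domain to a real flex, a solitary bitangent or a point at infinity. The count of vertices is thus reduced to Theorem~A.

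Since we work on the complex curve, the maximum principle takes the place of Rolle's theorem. Complex level sets were used for the Hawaii problem by T.\,Sheil-Small \cite[Chapter~9]{SS}, and counting nodal domains by Euler's formula is a standard device of spectral geometry, see \cite{Cheng}. For the lower bound we smooth a nodal curve, following \cite{PRS}, but we use ellipses in place of lines.

In Section~\ref{sec.def} we attach to a curve a function $H$ and describe its zero set locally. Section~\ref{sec.domains} contains the extremal argument and a general inequality for the number of vertices. In Section~\ref{sec.generic} we apply it to generic curves. Section~\ref{sec.examples} gives the extremal curves, and in Section~\ref{sec.main} we determine $v(d)$. Graphs of polynomials are treated in Section~\ref{sec.poly}.

\section{The function $H$ and the graph $G$. Definitions and basic properties}\label{sec.def}

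In this section and the next, $A\subset\mathbb C^2$ is a nonsingular irreducible real algebraic curve which has real points and is neither a line nor a circle. Let $C$ be the compact Riemann surface obtained by adding to $A$ finitely many \emph{points at infinity}, and let $\R C$ be its real locus. The points of $A$ are called \emph{finite}.

\begin{notation}
By $Z_\R(\kappa')$ we denote the number of vertices of $A$, each counted with the multiplicity of the zero of $\kappa'$.
\end{notation}

\subsection{The tangent angle and the support function}

The meromorphic function
\[
\zeta=\frac{dx+i\,dy}{dx-i\,dy}
\]
on $C$ is not constant, since $A$ is not a line. Its modulus is $1$ exactly where the tangent direction is real, and we put
\[
\Gamma=\{q\in C:\ |\zeta(q)|=1\}\supset\R C.
\]
A finite point at which $\zeta=0$ or $\zeta=\infty$ is called \emph{isotropic}. Such points are nonreal.

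Where $\zeta\neq0,\infty$, we write $\zeta=e^{2i\alpha}$ and $\alpha=a+ib$. Then $b=-\frac12\log|\zeta|$ is single-valued, $a$ is defined modulo $\pi$, and $(dx,dy)$ is proportional to $(\cos\alpha,\sin\alpha)$. Put
\[
P=y\cos\alpha-x\sin\alpha,\qquad T=x\cos\alpha+y\sin\alpha.
\]
The tangent line has the equation $Y\cos\alpha-X\sin\alpha=P$, and
\begin{equation}\label{eq.PT}
x=T\cos\alpha-P\sin\alpha,\qquad y=T\sin\alpha+P\cos\alpha,\qquad dP=-T\,d\alpha.
\end{equation}

\begin{definition}
At finite non-isotropic points we set
\[
H=\Im y\,\cos a-\Im x\,\sin a,\qquad \Phi=\frac{|H|}{\cosh b}.
\]
At isotropic points we set $\Phi=0$. The set $G\subset C$ consists of the zeroes of $\Phi$ and the points at infinity.
\end{definition}

The function $H$ is defined up to sign, its local branches are real-analytic, and it is invariant under real motions of the plane. The function $\Phi$ is single-valued and continuous on $A$, and $\R C\subset G$. By \eqref{eq.PT} we have $y\cos a-x\sin a=P\cosh b+iT\sinh b$, whence
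\begin{equation}\label{eq.H}
H=\Im P\,\cosh b+\Re T\,\sinh b.
\end{equation}
Also, $H=\Im(Ve^{-ia})$, where $V=\Im x+i\Im y$. So at a finite non-isotropic point
\begin{equation}\label{eq.V}
H=0\quad\Longleftrightarrow\quad V^2\,\overline{\zeta}\in[0,+\infty).
\end{equation}
In particular, $G$ is a compact semialgebraic set.

\subsection{Behaviour of $H$ near real points}

The next lemma shows how $H$ detects the vertices.

\begin{lemma}\label{lem.real}
Let $q$ be a finite real point at which $\kappa'$ vanishes to order $k\geqslant0$. After a motion of the plane, let $q$ be the origin and let the $x$-axis be tangent to $A$ at $q$. Then, with $m=k+3$ and some real $c\neq0$,
\begin{equation}\label{eq.local}
H=c\left(\Im x^m-m\Im x\,\Re x^{m-1}\right)+O(|x|^{m+1}).
\end{equation}
Every sufficiently small circle $|x|=\rho$ contains at least $2k+2$ points of $G$.
\end{lemma}

\begin{proof}
Let $y=y_0(x)$ be the osculating circle at $q$, or the tangent line if $\kappa(q)=0$. On $A$ we have $y=y_0(x)+cx^m+O(x^{m+1})$ with $m\geqslant3$ and $c\neq0$. Then $\kappa-\kappa(q)=m(m-1)cx^{m-2}+\dots$, so $m=k+3$.

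For the curve $y=y_0(x)$ the expression $H$ vanishes identically. This is clear for the line. For the circle $x=R\sin\alpha$, $y=R(1-\cos\alpha)$ it follows from
\[
\Im x=R\cos a\sinh b,\qquad \Im y=R\sin a\sinh b.
\]
Passing from $y_0$ to $y$ adds $c\Im x^m+O(|x|^{m+1})$ to $\Im y$, and adds $mc\Re x^{m-1}+O(|x|^m)$ to $a=\Re\arctan y'$. Since $a=O(|x|)$ and $\Im y=O(|x|^2)$, we obtain \eqref{eq.local}.

At $x=\rho e^{i\omega_j}$, where $\omega_j=j\pi/(m-1)$ and $j=1,\dots,k+1$, the bracket in \eqref{eq.local} equals $(-1)^{j+1}(m-1)\rho^m\sin\omega_j$. Hence $H$ has at least $k$ zeroes on the open upper half of a small circle. By conjugation, it has as many on the lower half. The two real points of the circle also belong to $G$.
\end{proof}

The function $H^2$ is real-analytic on the connected set of finite non-isotropic points, and by \eqref{eq.local} it is not identically zero. Therefore $G$ has empty interior. By the triangulation theorem for semialgebraic sets \cite[Chapter~9]{BCR}, $G$ is a finite graph in $C$. We write $\deg q$ for the number of half-branches of $G$ at a point $q\in G$. It equals the number of points of $G$ on a small circle around $q$.

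\subsection{The parameter $\sigma$ and the nonreal points of $G$}

Let $\sigma$ be real. Replacing $P$ by $P-i\sigma$ means passing to the parallel curve at an imaginary distance. This does not change $\alpha$ or $T$. Nor does it change $dP/d\alpha+d^3P/d\alpha^3$, which up to sign is the derivative of the radius of curvature. By \eqref{eq.H}, it replaces $H$ by $H-\sigma\cosh b$. All these functions satisfy one and the same equation.

\begin{lemma}\label{lem.pde}
At finite non-isotropic points outside $\Gamma$, the function
\[
u_\sigma=\frac{H-\sigma\cosh b}{\sinh b}
\]
satisfies, in any holomorphic local coordinate,
\begin{equation}\label{eq.pde}
\Delta u_\sigma=\frac{2|\alpha'|^2}{\sinh^2b}\,u_\sigma.
\end{equation}
If $u_\sigma$ has a local extremum equal to $0$ at some point, then $u_\sigma\equiv0$ near that point.
\end{lemma}

\begin{proof}
By \eqref{eq.H}, $u_\sigma=U\coth b+\Re T$, where $U=\Im P-\sigma$. The functions $U$, $b$ and $\Re T$ are harmonic. Moreover, $|\nabla b|^2=|\alpha'|^2$ and, by \eqref{eq.PT},
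\[
\nabla b\cdot\nabla U=\Re\bigl(P'\,\overline{\alpha'}\bigr)=-|\alpha'|^2\Re T.
\]
Consequently,
\[
\Delta u_\sigma=\frac{2\coth b}{\sinh^2b}\,|\alpha'|^2U+\frac{2}{\sinh^2b}\,|\alpha'|^2\Re T,
\]
which is \eqref{eq.pde}. The coefficient in \eqref{eq.pde} is continuous and nonnegative, so the last assertion is Hopf's strong maximum principle \cite[Theorem~3.5]{GT}.
\end{proof}

\begin{lemma}\label{lem.degree}
Let $q$ be a finite nonreal point of $G$. If $q$ is isotropic, then $\deg q\geqslant1$. Otherwise $\deg q\geqslant2$.
\end{lemma}

\begin{proof}
If $q$ is isotropic, then $V(q)\neq0$ and $\zeta$ has a zero or a pole at $q$. So the argument of $V^2\overline\zeta$ takes all values on each small circle around $q$, and the claim follows from \eqref{eq.V}.

Let $q$ be non-isotropic. It suffices to show that $H$ takes both signs in every neighbourhood of $q$, since then $G$ separates a small disc around $q$. If $b(q)\neq0$, this follows from Lemma~\ref{lem.pde} with $\sigma=0$.

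If $b(q)=0$, then $\Im P(q)=H(q)=0$. We have $\Im T(q)\neq0$, for otherwise $q$ would be real by \eqref{eq.PT}. Since $\alpha$ is holomorphic and not constant, there are two arcs of $\Gamma$ starting at $q$, with $\alpha$ increasing along the first and decreasing along the second. On these arcs $H=\Im P$ and $dH=-\Im T\,d\alpha$. Hence $H$ has opposite signs on them near $q$.
\end{proof}

\section{Bounds on the number of vertices in terms of the domains of $C\setminus G$}\label{sec.domains}

We call the connected components of $C\setminus G$ \emph{domains}. The following theorem is our counterpart of Tyaglov's choice of $\sigma_*$.

\begin{theorem}\label{th.contact}
Let $D$ be a domain.
\begin{itemize}
\item[\emph{I.}] If $\Phi$ tends to $0$ at every point at infinity in $\overline D$, then $D$ meets $\Gamma$.
\item[\emph{II.}] If $D$ is homeomorphic to a disc, then no simple closed curve in $\Gamma$ lies in $D$.
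\end{itemize}
\end{theorem}

\begin{proof}
I. The function $\Phi$ is positive and real-analytic in $D$, and it extends continuously by zero to the nonempty boundary of $D$. Put
\[
\sigma_*=\max_{\overline D}\Phi>0,
\]
and let the maximum be attained at $q_*\in D$. Choose the branch of $H$ that is positive near $q_*$. Then $H-\sigma_*\cosh b\leqslant0$ near $q_*$, with equality at $q_*$.

Suppose that $q_*\notin\Gamma$. Then $u_{\sigma_*}$ has a local extremum equal to $0$ at $q_*$. By Lemma~\ref{lem.pde}, $\Phi\equiv\sigma_*$ near $q_*$, and hence in all of $D$. This contradicts the boundary values of $\Phi$. Thus $q_*\in\Gamma$.

II. The function $b$ is harmonic in $D$, because $D$ contains no isotropic points and no points at infinity. Such a curve would bound a subdomain of $D$ with $b=0$ on its boundary. Then $b$ would vanish in this subdomain, and $\zeta$ would be constant.
\end{proof}

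\begin{theorem}\label{th.euler}
Let $N$ be the number of isotropic points, and let $M$ be the number of domains homeomorphic to a disc. If $\deg q\geqslant2$ at every point at infinity, then
\begin{equation}\label{eq.euler}
Z_\R(\kappa')\leqslant\frac N2-\chi(C)+M,
\end{equation}
where $\chi$ is the Euler characteristic.
\end{theorem}

\begin{proof}
We have
\[
\chi(G)=\sum_{q\in G}\Bigl(1-\frac{\deg q}2\Bigr),
\]
where only finitely many terms are nonzero. By Lemma~\ref{lem.real}, a vertex of multiplicity $k$ contributes at most $-k$. By Lemmata~\ref{lem.real} and~\ref{lem.degree} and the assumption, an isotropic point contributes at most $1/2$ and any other point at most $0$. Hence
\[
\chi(G)\leqslant \frac N2-Z_\R(\kappa').
\]
On the other hand, $\chi(C)=\chi(G)+\sum_D\chi(D)$. Each domain is a connected noncompact orientable surface of finite type. So $\chi(D)=1$ if $D$ is a disc and $\chi(D)\leqslant0$ otherwise. Thus $\chi(C)\leqslant\chi(G)+M$, and \eqref{eq.euler} follows.
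\end{proof}

\begin{example}
For a noncircular ellipse, $C$ is a sphere and $N=4$. From each end of the major axis, two arcs of $G$ lead to isotropic points. From each end of the minor axis, two arcs lead to the two points at infinity. There are four domains, all discs, and \eqref{eq.euler} is the equality $4=2-2+4$.
\end{example}

\section{Bounds on the number of vertices of generic curves}\label{sec.generic}

\begin{definition}\label{def.generic}
A real curve of degree $d\geqslant2$ is \emph{generic} if its projective closure has the following properties.
\begin{itemize}
\item[(a)] It is nonsingular over $\mathbb C$, and its dual has only ordinary nodes and cusps as singularities. In other words, all flexes are simple, and every multiple tangent touches the curve at exactly two points, neither of which is a flex.
\item[(b)] It meets the line at infinity transversally, and no intersection point is a flex or one of the circular points $(1:\pm i:0)$.
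\item[(c)] The tangent at each nonreal flex has a nonreal direction.
\end{itemize}
\end{definition}

Generic curves are dense among real curves of degree $d$. Indeed, it is classical that (a) holds outside a proper algebraic subset. Under (a), the tangent at a nonreal flex is a nonreal line, since otherwise it would touch the curve at two flexes. Such a line has exactly one real point, and its direction is real only if this point lies at infinity. Therefore (b) and (c) can be achieved by a real projective transformation arbitrarily close to the identity.

For the rest of this section $A$ is generic and has real points. Then $C$ is the projective closure of $A$ and has $d$ points at infinity. Let $r$ be the number of those that are real.

\begin{lemma}\label{lem.infinity}
Let $q$ be a point at infinity.
\begin{itemize}
\item[\emph{I.}] If $q$ is real, then $q$ is a simple critical point of $\zeta$, the function $\Phi$ tends to $0$ at $q$, and $\deg q\geqslant2$.
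\item[\emph{II.}] If $q$ is nonreal, then $q\notin\Gamma$ and $\deg q=2$. In particular, $q$ lies in the closure of at most two domains.
\end{itemize}
\end{lemma}

\begin{proof}
By (b), the tangent at $q$ is an affine line. Its direction is the point $q$ itself, which is not a circular point. The tangent line depends holomorphically on the point of $C$, so $\alpha$ and $P$ are holomorphic at $q$. By transversality and \eqref{eq.PT}, $T$ has a simple pole at $q$.

I. After a rotation, $s=1/x$ is a real local coordinate at $q$ and $y=c_0+c_1s+\dots$. Here $c_1\neq0$, since $q$ is not a flex. Then $\tan\alpha=dy/dx=-c_1s^2+\dots$, so the critical point is simple. We have $b=O(|s|^2)$, $\Im P=O(|s|)$ and $T=O(1/|s|)$, and \eqref{eq.H} gives $\Phi\to0$. Finally, $\deg q\geqslant 2$ because the curve $\R C\subset G$ passes through $q$.

II. The tangent direction at $q$ is nonreal, so $b(q)\neq0$. In the local coordinate $s=1/T$, formula \eqref{eq.H} becomes
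\[
|s|^2H=\Re s\,\sinh b+|s|^2\Im P\,\cosh b.
\]
The right-hand side is real-analytic, vanishes at $s=0$ and has a nonzero gradient there. Hence $G$ is a smooth arc near $q$.
\end{proof}

\begin{lemma}\label{lem.discs}
At most $d^2-r$ domains are homeomorphic to a disc.
\end{lemma}

\begin{proof}
Let $w$ and $t$ be as in Theorem~A. The finite critical points of $\zeta$ on $\Gamma$ are flexes. They are real by (c) and simple by (a). Together with Lemma~\ref{lem.infinity}, this shows that $\Gamma$ is a smooth curve except at $w+r$ real points. At each of these points it has four half-branches, two of which lie in $\R C$. Near every other real point, $\Gamma$ coincides with $\R C$.

A nonreal point of $\Gamma\cap G$ is finite, and $\alpha$ and $P$ are real there by \eqref{eq.H}. So the tangent at this point is real and is a solitary bitangent. There are at most $2t$ such points.

It follows that $\Gamma\setminus G$ is a one-dimensional manifold with at most $2(w+r)+4t$ ends. Its components are therefore simple closed curves and at most $w+r+2t$ open arcs.

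Let $D$ be a domain homeomorphic to a disc, and suppose that $\overline D$ contains no nonreal point at infinity. By Lemma~\ref{lem.infinity} and part~I of Theorem~\ref{th.contact}, $D$ meets $\Gamma$. Hence $D$ contains a whole component of $\Gamma\setminus G$, and by part~II of Theorem~\ref{th.contact} this component is an open arc. So there are at most $w+r+2t$ such domains.

By Lemma~\ref{lem.infinity}, at most $2(d-r)$ domains have a nonreal point at infinity in their closure. Theorem~A now gives
\[
M\leqslant w+2t+r+2(d-r)=d(d-2)+2d-r=d^2-r.\qedhere
\]
\end{proof}

\begin{theorem}\label{th.generic}
For a generic curve of degree $d$ with $r$ real points at infinity,
\begin{equation}\label{eq.generic}
Z_\R(\kappa')\leqslant d(3d-4)-r.
\end{equation}
\end{theorem}

\begin{proof}
We may assume that the curve has real points. The isotropic points satisfy one of the two systems $f=f_x\pm if_y=0$, so $N\leqslant2d(d-1)$ by B\'ezout's theorem. Also, $\chi(C)=2-(d-1)(d-2)=-d(d-3)$. By Lemma~\ref{lem.infinity}, Theorem~\ref{th.euler} applies. Together with Lemma~\ref{lem.discs}, it yields
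\[
Z_\R(\kappa')\leqslant d(d-1)+d(d-3)+d^2-r=d(3d-4)-r.\qedhere
\]
\end{proof}

\section{Curves with the maximal number of vertices}\label{sec.examples}

In this section we count sign changes of $\kappa'$ along nonsingular real arcs. Any finite collection of sign changes persists under small perturbations of the equation.

\subsection{Smoothing of a node}

Let the curve $f=0$ have an ordinary double point $q$ with two real branches $B_1$ and $B_2$, and let $g$ be a real polynomial with $g(q)\neq0$. Let $\kappa'_j$ be the value of $\kappa'$ on $B_j$ at $q$. Choose unit tangent vectors $e_j$ of the branches and put $\ell_j(z)=\det(e_j,z-q)$ for $z\in\R^2$. The quadratic part of $f$ at $q$ is $\lambda\ell_1\ell_2$ with $\lambda\neq0$. We call
\begin{equation}\label{eq.residues}
c_1=\frac{g(q)}{\lambda\det(e_2,e_1)},\qquad c_2=\frac{g(q)}{\lambda\det(e_1,e_2)}=-c_1
\end{equation}
the \emph{residues} on $B_1$ and $B_2$. In positively oriented orthonormal coordinates with origin $q$ and $x$-axis along $e_j$, the number $c_j$ is the residue at $x=0$ of $g/f_y$ restricted to $B_j$.

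Vertices of level curves near a saddle were studied by A.\,Diatta and P.\,Giblin \cite{DG}, and the first two vertices in the next lemma are those used in \cite{PRS}. We prove the form of the statement that we need.

\begin{lemma}\label{lem.node}
For small $\varepsilon>0$, the function $\kappa'$ on the curve $f=\varepsilon g$ has two sign changes at a distance of order $\varepsilon^{1/2}$ from $q$. For each $j$ with $c_j\kappa'_j>0$, it has two more sign changes along $B_j$, at a distance of order $\varepsilon^{1/4}$ from $q$.
\end{lemma}

\begin{proof}
After a dilation with centre $q$ and ratio $\varepsilon^{-1/2}$, the equation of the curve converges to that of the hyperbola $\lambda\ell_1\ell_2=g(q)$. On each branch of a hyperbola, $\kappa'$ changes sign. This proves the first assertion.

In the coordinates adapted to $B_j$, write $f=(y-y_0(x))W(x,y)$ near $q$, where $y=y_0(x)$ is the branch $B_j$. Put
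\[
\delta=\varepsilon^{1/4},\qquad x=\delta\xi,\qquad y=y_0(x)+\delta^3\psi.
\]
The equation $f=\varepsilon g$ becomes $\psi W/\delta=g$. It is analytic in $(\xi,\psi,\delta)$, and at $\delta=0$ it reduces to $\xi\psi=c_j$. By the implicit function theorem, it has a solution $\psi(\xi,\delta)$ converging to $c_j/\xi$, with all derivatives, on compact subsets of $\R\setminus\{0\}$. Therefore
\[
y'\to0,\qquad y''\to y_0''(0),\qquad y'''\to y_0'''(0)-6c_j\xi^{-4}.
\]
So $\kappa'\to\kappa'_j-6c_j\xi^{-4}$. If $c_j\kappa'_j>0$, this limit changes sign at $\xi=\pm(6c_j/\kappa'_j)^{1/4}$.
\end{proof}

By \eqref{eq.residues}, if $\kappa'_1\kappa'_2<0$, then a suitable sign of $g(q)$ produces six vertices near $q$. We now arrange for this to happen at all crossings of a family of ellipses.

\subsection{Arrangements of ellipses}

\begin{theorem}\label{th.lower}
For every $d\geqslant2$ there is a generic curve of degree $d$ on which $\kappa'$ has at least $d(3d-4)$ sign changes if $d$ is even, and at least $d(3d-4)-1$ if $d$ is odd.
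\end{theorem}

\begin{proof}
Let $k=[d/2]$ and $0=\theta_1<\dots<\theta_k<\pi/2$. Let $E_j$ be the ellipse $x^2/4+y^2=1$ rotated about the origin through the angle $\theta_j$. In polar coordinates $(\rho,\omega)$ it is given by
\[
\rho^{-2}=\tfrac58-\tfrac38\cos2(\omega-\theta_j).
\]
The curvature is largest at the ends of the major axis and strictly monotone between the axes. Hence the sign of $\kappa'$ on $E_j$ is that of $-\sin2(\omega-\theta_j)$.

Two ellipses $E_i$ and $E_j$ meet at the four points with $\omega\equiv(\theta_i+\theta_j)/2\pmod{\pi/2}$, and by B\'ezout's theorem they meet transversally. At these points
\[
\sin2(\omega-\theta_i)=-\sin2(\omega-\theta_j)\neq0,
\]
so the two values of $\kappa'$ have opposite signs. No three ellipses have a common point, since the cosine takes each value at most twice in a period.

For odd $d$, add the line $L$ given by $y=h$, where $h>0$ is so small that $L$ avoids the crossings of the ellipses. The line meets each ellipse transversally at two points, one with $\omega$ slightly greater than $0$ and one with $\omega$ slightly less than $\pi$. For small $h$, the value of $\kappa'$ on the ellipse is negative at exactly one of these $2k$ points, namely at the first point on $E_1$. It is positive at all the others.

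Let $f$ be the product of the equations of the components, so that $\deg f=d$. We claim that a real polynomial $g$ of degree at most $d-1$ can take arbitrary prescribed values at the nodes; this is the independence underlying Brusotti's theorem \cite{Brusotti}. Given a node $q$, take the product of the equations of the components not passing through $q$. For each of the other three (or one) common points of the two components through $q$, multiply by a linear function vanishing at that point but not at $q$. The result has degree at most $d-1$ and vanishes at all nodes except $q$. This proves the claim.

Choose the signs of the values $g(q)$ so that, on every branch of an ellipse through a node, the residue has the same sign as $\kappa'$. At the crossings of two ellipses this is possible by \eqref{eq.residues}. Consider the curve $f=\varepsilon g$ for small $\varepsilon>0$. The four vertices of each ellipse are not nodes, so they persist. By Lemma~\ref{lem.node}, each crossing of two ellipses gives six more sign changes. So far we have
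\[
4k+24\binom k2=12k^2-8k
\]
sign changes. For $d=2k$ this equals $d(3d-4)$.

Let $d=2k+1$. By Lemma~\ref{lem.node}, each of the $2k$ nodes $(x_\nu,h)$ on $L$ gives four sign changes. Near a compact part of $L$ free of nodes, the curve has the form $y=h+\varepsilon R(x)+O(\varepsilon^2)$, where
\[
R(x)=\frac{g(x,h)}{f_y(x,h)}=\mathrm{const}+\sum_{\nu=1}^{2k}\frac{\gamma_\nu}{x-x_\nu}
\]
and the $\gamma_\nu$ are the residues on $L$. There we have
\[
\frac{\kappa'}{\varepsilon}\longrightarrow R'''(x)=-6\sum_{\nu=1}^{2k}\frac{\gamma_\nu}{(x-x_\nu)^4}.
\]
By \eqref{eq.residues} and our choice of signs, exactly one residue, say $\gamma_1$, is positive.

Fix $\eta>0$ smaller than half the least distance between the points $x_\nu$. The absolute values of $g$ at the nodes are still at our disposal. Take $|\gamma_2|,\dots,|\gamma_{2k}|$ so small compared with $\gamma_1$ that $R'''(x_\nu\pm\eta)<0$ for all $\nu\geqslant2$. Since $R'''\to+\infty$ at these $x_\nu$, we obtain $2(2k-1)$ further sign changes, which stay away from the nodes as $\varepsilon\to0$. The total is
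\[
12k^2-8k+8k+2(2k-1)=12k^2+4k-2=d(3d-4)-1.
\]
In both cases, one more small perturbation makes the curve generic.
\end{proof}

\section{Solution of the problem of Piene, Riener and Shapiro}\label{sec.main}

It remains to remove the genericity assumption from the upper bound.

\begin{theorem}\label{th.main}
Let $d\geqslant2$. A real plane algebraic curve of degree $d$, possibly singular or reducible, has at most $d(3d-4)$ vertices if $d$ is even, and at most $d(3d-4)-1$ vertices if $d$ is odd. For every $d$, the bound is attained by a nonsingular curve.
\end{theorem}

\begin{proof}
A generic curve of odd degree has $r\geqslant1$. So for generic curves the bounds follow from Theorem~\ref{th.generic}, and by Theorem~\ref{th.lower} they are attained. A conic has at most four vertices, so we assume that $d\geqslant3$.

Let $S$ be a finite set of vertices of an arbitrary curve $f=0$ of degree $d$. Let $S_0\subset S$ consist of the vertices at which $\kappa'$ does not change sign. For $q\in S_0$, take orthonormal coordinates with origin $q$ and $x$-axis along the tangent. If $\deg g\leqslant d$, then near $q$ the curve $f=\varepsilon g$ is a graph
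\[
y=y_0(x)+\varepsilon\,\frac{g}{f_y}(x,y_0(x))+O(\varepsilon^2).
\]
Let $K(x,\varepsilon)$ be the function $\kappa'$ on this graph. The number $\Lambda_q(g)=\partial_\varepsilon K(0,0)$ depends linearly on $g$, and $\Lambda_q(x^3)=6/f_y(q)\neq0$. Hence there is a polynomial $g$ with $\Lambda_q(g)\neq0$ for all $q\in S_0$.

For each $q\in S_0$, the function $K(x,0)$ has a constant sign for small $x\neq0$. For one of the two signs of small $\varepsilon$, the value $K(0,\varepsilon)$ has the opposite sign, and then $q$ splits into at least two sign changes. One sign of $\varepsilon$ does this for at least half of the points of $S_0$. The sign changes at the points of $S\setminus S_0$ persist. We thus obtain a curve on which $\kappa'$ has at least $|S|$ sign changes, and the same is true for a nearby generic curve of degree $d$. Theorem~\ref{th.generic} now gives the required bound on $|S|$.
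\end{proof}

\begin{remark}
The projective evolute of a generic curve also has a cusp for each point of the curve at infinity. If the real cusps of this kind are counted together with the vertices, then Theorems~\ref{th.generic} and~\ref{th.lower} show that the maximum over generic curves is $d(3d-4)$ for both parities of $d$.
\end{remark}

\section{Bounds on the number of vertices of graphs of polynomials}\label{sec.poly}

Let $p$ be a real polynomial of degree $n\geqslant2$, and let $A$ be its graph. This curve is not generic, but Sections~\ref{sec.def} and~\ref{sec.domains} apply to it. Now $C$ is the Riemann sphere with coordinate $x$, the only point at infinity is real, and $\tan\alpha=p'(x)$.

\begin{lemma}\label{lem.far}
If $|x|$ is sufficiently large and $\Im x\neq0$, then $x\notin G$.
\end{lemma}

\begin{proof}
Write $x=\xi+i\eta$. Then $\Im p(x)=\eta\mu$, where $\mu$ is the mean value of $\Re p'(\xi+iu)$ for $u$ between $0$ and $\eta$.

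We claim that $|p'(\xi+iu)|<|p'(x)|$ whenever $|u|<|\eta|$ and $|x|$ is large. This is clear for each real linear factor of $p'$. For a factor $(x-\beta)^2+\gamma^2$ with real $\beta$ and $\gamma$, the squared modulus at $\xi+i\eta$ exceeds that at $\xi+iu$ by
\[
(\eta^2-u^2)\left(\eta^2+u^2+2(\xi-\beta)^2-2\gamma^2\right),
\]
which is positive if $|x-\beta|^2>2\gamma^2$. The claim follows, and hence $|\mu|<|p'(x)|$.

For large $|x|$, the number $\tau=1/p'(x)$ satisfies $|\tau|<1$. In particular, $x$ is not isotropic, and we may take $\alpha=\pi/2-\arctan\tau$. Since
\[
2\Re\arctan\tau=\arg\left(1-|\tau|^2+2i\Re\tau\right),
\]
we have $|\Re\arctan\tau|\leqslant\arctan|\tau|$. Thus $\sin a>0$ and $|\cot a|\leqslant|\tau|$. It follows that $|\mu\cot a|<1$ and
\[
H=\eta\,\sin a\,(\mu\cot a-1)\neq0.\qedhere
\]
\end{proof}

\begin{theorem}\label{th.poly}
For a real polynomial $p$ of degree $n\geqslant2$, the polynomial
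\[
p'''\left(1+p'^2\right)-3p'p''^2
\]
has at most $n-1$ real zeroes, counting multiplicities. In particular, the Edwards--Gordon conjecture is true.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem.far}, the point at infinity has degree $2$ in $G$, and there are exactly two unbounded domains. We show that there are no bounded ones.

Suppose that $D$ is a bounded domain. By part~I of Theorem~\ref{th.contact}, it meets $\Gamma$. At the finite points of $\Gamma$, the number $\sigma=p'(x)$ is real, and we put
\[
J(x)=\Im\bigl(p(x)-\sigma x\bigr)=\frac{H}{\cos a}.
\]
The function $J$ is continuous on the compact set $\Gamma\cap\overline D$. It vanishes on $\Gamma\cap\partial D$ and nowhere on $\Gamma\cap D$. So $|J|$ attains a positive maximum at some point $x_*\in\Gamma\cap D$, and $\Im x_*\neq0$.

Since $p'$ is not constant, there are arcs of $\Gamma$ starting at $x_*$ along which $\sigma$ increases and decreases, respectively. On these arcs $dJ=-\Im x\,d\sigma$. Hence $|J|$ strictly increases along one of them, which is a contradiction.

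Thus $M\leqslant2$. The isotropic points are the zeroes of $1+p'^2$, so $N\leqslant2(n-1)$. Theorem~\ref{th.euler} gives
\[
Z_\R(\kappa')\leqslant(n-1)-2+2=n-1.\qedhere
\]
\end{proof}

\begin{remark}
The bound is attained for every $n$. If $p''$ has $n-2$ distinct real zeroes, then $\kappa$ vanishes at these points and tends to $0$ at $\pm\infty$. By Rolle's theorem, $\kappa'$ then has at least $n-1$ real zeroes.
\end{remark}

\end{document}
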